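\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\disc}{disc}

\title{Uniform chain partitions of grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
A conjecture of Hsu, Logan and Shahriari, extending one of F\"uredi, predicts that the grid $[k]^n$ can be partitioned into the minimum number of chains so that the sizes of any two chains differ by at most one. We prove this for all but finitely many grids. In fact, the sizes can be prescribed. There is an absolute constant $\epsilon>0$ such that if $n\geq 3$, $k^n$ is large and $w$ is the width of $[k]^n$, then any $w$ integers with sum $k^n$, each within a factor $1\pm\epsilon$ of their average, are the sizes of the chains in a partition of $[k]^n$.
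\end{abstract}

\section{Introduction}

The \emph{grid} $[k]^n$ consists of the $n$-tuples with entries in $[k]=\{1,\dots,k\}$, where $x\leq y$ if $x_i\leq y_i$ for all $i$. Thus $[2]^n$ is the Boolean lattice. By Dilworth's theorem, the least number of chains in a partition of a poset equals its \emph{width}, the size of a largest antichain. Call a chain partition \emph{uniform} if it has this least number of chains and their sizes differ by at most one. The following problem was raised in 1985.

\begin{conjecture}[F\"uredi \cite{F}]\label{conj:F}
For every $n$, the Boolean lattice $[2]^n$ has a uniform chain partition.
\end{conjecture}

Hsu, Logan, Shahriari and Towse \cite{HLST1,HLST2} found minimum partitions of $[2]^n$ with all sizes between $\Omega(\sqrt n)$ and $O(\sqrt{n\log n})$, and Tomon \cite{T1} found one with all sizes $\Theta(\sqrt n)$. Sudakov, Tomon and Wagner \cite{STW} proved the conjecture asymptotically: all but a $o(1)$ proportion of the chains can be made to have $1+o(1)$ times the average size.

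A graded poset is a \emph{normalized matching poset} if, for every up-set, the proportion of a level covered by it is a non-decreasing function of the level. Grids have this property, and their level sizes form a symmetric, unimodal sequence. Hence they are covered by the next conjecture.

\begin{conjecture}[Hsu, Logan, Shahriari \cite{HLS}]\label{conj:HLS}
Every rank-symmetric, unimodal normalized matching poset has a uniform chain partition.
\end{conjecture}

In \cite{HLS} this is proved for subspace lattices. For grids with general $k$, the best result we know of is due to Tomon \cite{T1}: there is a minimum partition in which every chain has at least about half of the average size. It is the key tool in his bound for forbidden induced subposets of grids \cite{T3}, and it is also used in counting the antichains of grids \cite{FRT}. We prove Conjecture \ref{conj:HLS} for grids, up to finitely many cases.

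\begin{theorem}\label{thm:uniform}
There exists $N_0$ such that every grid $[k]^n$ with at least $N_0$ elements has a uniform chain partition.
\end{theorem}

The case $k=2$ is Conjecture \ref{conj:F} for large $n$. The main point is that no relation between $k$ and $n$ is assumed: the theorem applies to the cube $[k]^3$, and also when $n$ is large and $k$ is arbitrarily large in terms of $n$. For $n\leq2$ the statement is trivial. For $n\geq 3$ we prove more.

\begin{theorem}\label{thm:main}
There exist $\epsilon>0$ and $N_0$ with the following property. Let $n\geq3$ and $k^n\geq N_0$, let $w$ be the width of $[k]^n$, and let $\ell=k^n/w$. If $\ell_1,\dots,\ell_w$ are integers with sum $k^n$ and $|\ell_i-\ell|\leq\epsilon\ell$, then $[k]^n$ can be partitioned into chains of sizes $\ell_1,\dots,\ell_w$.
\end{theorem}

Here $\ell=\Theta(k\sqrt n)$. For $k=2$, this is a range of Griggs's conjecture \cite{G} on the possible sizes in a chain partition. The next corollary extends to grids, and to unequal sizes, the theorems of Lonc \cite{L} and Tomon \cite{T2} on partitioning $[2]^n$ into chains of a given size.

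\begin{corollary}\label{cor:small}
Under the assumptions of Theorem \ref{thm:main} on $k$ and $n$, any positive integers with sum $k^n$, each at most $\epsilon\ell$, are the sizes of the chains in a partition of $[k]^n$.
\end{corollary}

As in \cite{STW}, we cut pieces off long chains and attach them to short ones. To make the sizes exact, we start from a random partition that is evenly spread over the grid. This is constructed in Section \ref{sect:paths}, using the matroid rounding theorem of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}. From there, large and fixed dimension need different arguments, given in Sections \ref{sect:large} and \ref{sect:fixed}. The main theorem is deduced in Section \ref{sect:proof}, and Section \ref{sect:remarks} contains some remarks.

\section{Shadows and random paths}\label{sect:paths}

From now on $k\geq2$ and $n\geq3$, and we identify $[k]^n$ with $\{0,\dots,k-1\}^n$. The \emph{height} of $x$ is $x_1+\dots+x_n-\lfloor n(k-1)/2\rfloor$. Let $A_h$ be the level of height $h$, let $m_h=|A_h|$, and write $d_h(U)=|U\cap A_h|/m_h$. We omit floors when they do not matter.

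We use the following standard facts \cite{A}. The sequence $(m_h)$ is symmetric and log-concave, and $w=m_0$. For an up-set $U$, the density $d_h(U)$ is non-decreasing in $h$. Equivalently, there is a Markov chain that moves to a larger element of the next level at each step and is uniformly distributed on every level. We fix one and call it the \emph{flow}; it can also be run downwards. Since the grid is self-dual, each statement below has a mirror image. Reflection may shift heights by one, which will not matter.

Let $p$ and $p'$ be the distributions of the first coordinate on a lower and a higher level. Log-concavity in dimension $n-1$ gives
\begin{equation}\label{eq:J}
J(t,t'):=p(t)p'(t')-p'(t)p(t')\geq0\qquad\text{for }t<t'.
\end{equation}

\begin{lemma}\label{lem:expand}
Let $U$ be an up-set, $a<b$ and $\alpha=d_a(U)$. Then $d_b(U)\geq\alpha+\frac{b-a}{nk}\min\{\alpha,1-\alpha\}$.
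\end{lemma}

\begin{proof}
Assume $\alpha>0$. By the Clements--Lindstr\"om theorem \cite{CL}, among subsets of a level with a given size, the lexicographically last one has the smallest upper shadow in every higher level. So we may assume that $U$ is generated by the elements of $A_a$ with $x_1>t$, together with a proportion $\gamma>0$ of those with $x_1=t$. Then $U$ contains all elements of $A_b$ with $x_1>t$. By normalized matching in dimension $n-1$, it contains at least a proportion $\gamma$ of those with $x_1=t$.

Let $p,p'$ correspond to $A_a,A_b$, and let $\phi$ be the piecewise linear function through the points $(p(x_1\geq j),p'(x_1\geq j))$, $0\leq j\leq k$. We have shown that $d_b(U)\geq\phi(\alpha)$. By (\ref{eq:J}), $\phi(\alpha)-\alpha$ is concave and non-negative. By symmetry of the coordinates, the means of $p'$ and $p$ differ by $(b-a)/n$. So $p'(x_1\geq j)-p(x_1\geq j)\geq(b-a)/(nk)$ for some $j$, and concavity finishes the proof.
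\end{proof}

Call a random subset $T$ of a finite set \emph{fair} if $|T|$ is constant, every element lies in $T$ with the same probability $q$, and every set $S$ satisfies $\mathbb P(S\subset T)\leq q^{|S|}$ and $\mathbb P(S\cap T=\emptyset)\leq(1-q)^{|S|}$. A uniformly random subset of given size is fair, and so is the complement of a fair set. Fair sets obey Chernoff's inequality (see \cite[Corollary 1.2]{CVZ}): if $g$ takes values in $[0,\eta]$, $g(T)=\sum_{x\in T}g(x)$ and $\mathbb Eg(T)\leq\mu$, then
\begin{equation}\label{eq:chernoff}
\mathbb P(|g(T)-\mathbb Eg(T)|>\lambda)\leq2e^{-\lambda^2/(3\eta\mu)}\qquad\text{for }0<\lambda\leq\mu.
\end{equation}
We need the following case of \cite[Theorem 1.1]{CVZ}.

\begin{theorem}[Chekuri, Vondr\'ak, Zenklusen \cite{CVZ}]\label{thm:CVZ}
If the base polytope of a matroid contains a constant vector, then the matroid has a fair random base.
\end{theorem}

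Let $h\geq0$. The subsets of $A_h$ that can be matched to larger elements of $A_{h+1}$ form a transversal matroid. The flow gives a fractional matching that covers $A_{h+1}$ fully and each element of $A_h$ with weight $m_{h+1}/m_h$. This is a convex combination of matchings, so Theorem \ref{thm:CVZ} applies. Hence there is a random matching of $A_{h+1}$ into $A_h$ whose image is fair.

Choose such matchings independently for all $h\geq0$, and their mirror images for $h\leq0$. Their union partitions the grid into $w$ chains, which we call \emph{paths}. A path $P$ has one element $P(h)$ at each height $-t^-(P)\leq h\leq t^+(P)$, where $t^\pm(P)\geq0$. Exactly $m_t-m_{t+1}$ paths have $t^+=t$.

We shall mostly treat the two sides separately. The \emph{upper half} of a path is its part of non-negative height. It gets a \emph{target} $\tau$, the number of elements of positive height that it should have in the end. If it currently ends at height $t$, its \emph{excess} is $t-\tau$. It is a \emph{donor} if the excess is positive, and a \emph{receiver} with \emph{deficit} $\tau-t$ if the excess is negative.

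A donor \emph{serves} a receiver of deficit $d$ by handing over its top $d$ elements. The receiver is then finished, and the donor's excess drops by $d$, possibly below zero. This is the basic step of Walker's alias method \cite{W}. If both have target $s$ and the donor has excess $e$, then the receiver ends at height $s-d$ and the new piece begins at height $s-d+e+1$. Their union need not be a chain. We therefore plan the transfers by looking at heights only, and then use Hall's theorem to find comparable partners.

\section{Grids of large dimension}\label{sect:large}

\begin{theorem}\label{thm:large}
There exist $\epsilon>0$ and $n_0$ such that the conclusion of Theorem \ref{thm:main} holds for all $n\geq n_0$ and all $k\geq2$.
\end{theorem}

In this section $n\to\infty$, and all estimates are uniform in $k$. Put
$$\sigma^2=n(k^2-1)/12,\qquad D=kn,\qquad K=\lceil kn^{0.3}\rceil.$$

\begin{lemma}\label{lem:levels}
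If $|h|\leq kn^{0.95}$, then $\log\frac{m_h^2}{m_{h-1}m_{h+1}}=\frac{1+o(1)}{\sigma^2}$.
\end{lemma}

\begin{proof}
Let $X$ take the value $t\in\{0,\dots,k-1\}$ with probability proportional to $e^{\lambda t}$, where $\lambda$ is chosen so that $n\mathbb EX$ is the coordinate sum on $A_h$. Then $\lambda k=o(1)$ and $n\operatorname{Var}X=(1+o(1))\sigma^2$. Let $\varphi$ be the characteristic function of $X-\mathbb EX$. The numbers
$$q_j=\frac1{2\pi}\int_{-\pi}^\pi\varphi(\theta)^ne^{-ij\theta}\,d\theta$$
are proportional to $e^{\lambda j}m_{h+j}$.

For $|\theta|\leq\pi$, summing the geometric series gives $|\varphi(\theta)|=O(1/(k|\theta|))$, and comparison with the uniform distribution gives $1-|\varphi(\theta)|^2=\Omega(\min\{1,k^2\theta^2\})$. So $|\varphi(\theta)|^2\leq1/(1+ck^2\theta^2)$ for an absolute $c>0$. Also, $\varphi(u/\sigma)^n\to e^{-u^2/2}$. By dominated convergence,
$$\sigma q_0\to(2\pi)^{-1/2},\qquad\sigma^2(q_1-q_{-1})\to0,\qquad\sigma^3(2q_0-q_1-q_{-1})\to(2\pi)^{-1/2}.$$
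Hence $q_{-1}q_1=q_0^2(1-(1+o(1))/\sigma^2)$.
\end{proof}

Summing these second differences, and using log-concavity for the tails, we get $\ell=(\sqrt{2\pi}+o(1))\sigma$. For $0\leq h=x\sigma=O(\sigma)$ we also get
\begin{equation}\label{eq:gauss}
m_h=(e^{-x^2/2}+o(1))w,\qquad m_h-m_{h+1}=(xe^{-x^2/2}+o(1))\frac w\sigma.
\end{equation}
Moreover, in this range $m_h-m_{h+1}=\Omega(w/\sigma^2)$, unless $h=0$ and $m_0=m_1$.

\subsection{Matchings between distant levels}

We shall match sets of density as small as $D^{-2}$. For this we need a replacement for the flow in which every transition probability is tiny in terms of both $n$ and $k$.

\begin{lemma}\label{lem:spread}
Let $0\leq a\leq3\sigma$. There is a function $\psi:A_a\times A_{a+K}\to[0,D^{-20}/w]$, supported on comparable pairs, whose marginals on the two levels lie pointwise between $1-n^{-2}$ times the uniform distribution and the uniform distribution.
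\end{lemma}

\begin{proof}
We generate $x\in A_a$ and $y\in A_{a+K}$ one coordinate at a time, in a uniformly random order. Suppose that the remaining $n'$ coordinates must have sum $r$ in $x$ and sum $r'$ in $y$. If $n-n'\geq n^{0.9}$ or $r'-r<K/2$, we \emph{stop}, and choose all of them using the flow of $[k]^{n'}$.

Otherwise, let $p,p'$ be the distributions of one coordinate on these two levels of $[k]^{n'}$. Give the next pair $(x_i,y_i)$ the value $(t,t')$ with probability $J(t,t')$ for $t<t'$, and the value $(t,t)$ with probability $p(t)-\sum_{t'>t}J(t,t')\geq0$. By (\ref{eq:J}), this is a distribution with marginals $p$ and $p'$. By backward induction, given the choices made so far, the rest of $x$ is uniform on its level, and so is the rest of $y$. In particular $x$ and $y$ are uniform, and $x\leq y$.

Before we stop, $r$ and $r'$ are within $O(kn^{0.9})$ of the middle. Lemma \ref{lem:levels} in dimension $n'-1$ shows that $p(t),p'(t)=(1+o(1))/k$ and
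$$\log\frac{p(t)p'(t')}{p'(t)p(t')}=(1+o(1))\frac{(t'-t)(r'-r)}{\sigma^2}=o(1).$$
Condition on $x$, the order and the earlier choices. Then, for $t'>x_i$, the probability that $y_i=t'$ is
\begin{equation}\label{eq:jump}
J(x_i,t')/p(x_i)=\Theta\big((t'-x_i)n^{-0.7}k^{-2}\big).
\end{equation}

A \emph{jump} is a coordinate, chosen before stopping, with $y_i-x_i\geq k/10$. At least $n/5$ coordinates of $x$ are at most $2(k-1)/3$, and by (\ref{eq:jump}) each of these, if reached, is a jump with conditional probability $\Omega(n^{-0.7})$. Any coordinate has $y_i>x_i$ with conditional probability $O(n^{-0.7})$, and stopping because $r'-r<K/2$ requires at least $n^{0.3}/2$ such coordinates. By Chernoff's inequality, for every $x$ there are at least $70$ jumps with conditional probability at least $1-n^{-2}$. By symmetry, the same holds given $y$.

Let $\psi(x,y)$ be the probability that the outcome is $(x,y)$ and there are at least $70$ jumps. The marginals are as required. Given $x$ and $y$, at most $10K/k$ coordinates can be jumps. So (\ref{eq:jump}) gives
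$$\psi(x,y)\leq m_a^{-1}(10K/k)^{70}\,O(n^{-0.7}/k)^{70}\leq D^{-20}/w.\qedhere$$
\end{proof}

Fix $0\leq a\leq2\sigma$. From an element $x$ with height in $[0,a]$, follow the flow to $A_a$, and then move to $A_{a+K}$ with probabilities proportional to $\psi$. Let $g_z(x)$ be the probability of arriving at $z\in A_{a+K}$. Similarly, from $y$ of height at least $a+3K$, follow the flow down to $A_{a+3K}$, use $\psi$ to move to $A_{a+2K}$, and let $g_z(y)$ be the probability of arriving at $z$. We have $0\leq g_z\leq2D^{-20}$. If $z\in A_b$, the average of $g_z$ over any level of its domain is $(1\pm2n^{-2})/m_b$.

A \emph{test} is the restriction of some $g_z$, for some $a$, to one level. There are at most $e^{2D}$ tests, and each has sum at most $20$. For $S\subset A_h$, let $\disc(S)$ be the maximum of $|g(S)-d_h(S)g(A_h)|$ over the tests $g$ on $A_h$. By (\ref{eq:chernoff}), a fair random subset $S'$ of $S$ satisfies
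\begin{equation}\label{eq:disc}
\disc(S')\leq\disc(S)+D^{-9}\quad\text{with probability at least }1-e^{-D}.
\end{equation}

\begin{lemma}\label{lem:hall}
Let $0\leq a\leq2\sigma$. Let $X$ be a set with heights in $[0,a]$ and $Y$ a set with heights at least $a+3K$, where $|X|=|Y|\geq w/D^2$. Suppose that $\sum_h\disc(X\cap A_h)\leq4D^{-5}$, and the same for $Y$. Then there is a bijection $X\to Y$ sending each element to a larger one.
\end{lemma}

\begin{proof}
Put $\mu(z)=g_z(X)/|X|$ on $A_{a+K}$ and $\nu(z)=g_z(Y)/|Y|$ on $A_{a+2K}$. These are probability distributions, pointwise within a factor $1\pm\theta$ of uniform, where $\theta=3n^{-2}$.

Let $X'\subset X$ generate the up-set $U$. Then $|X'|\leq\mu(U)|X|$ and $|Y\cap U|\geq\nu(U)|Y|$. Write $\alpha=d_{a+K}(U)$, $\alpha'=d_{a+2K}(U)$ and $\beta=\min\{\alpha,1-\alpha\}$. Considering both $U$ and its complement, we get
$$\mu(U)\leq\alpha+\theta\beta,\qquad\nu(U)\geq\alpha'-\theta(\beta+\alpha'-\alpha).$$
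Lemma \ref{lem:expand} gives $\alpha'-\alpha\geq\beta/n$, so $\nu(U)\geq\mu(U)$. This is Hall's condition.
\end{proof}

\subsection{Planning the transfers}

Let $\delta$ be a small absolute constant and let $\epsilon$ be much smaller. Put
$$s=\sqrt{\pi/2}\,\sigma=(1/2+o(1))\ell,\qquad L=\lceil\delta s\rceil,\qquad T=\lfloor(1/2+10\epsilon)\ell\rfloor.$$
Write $\ell_i=\tau_i^++\tau_i^-+1$ as follows. Take $\tau^+_i=T$ for $\lfloor w/3\rfloor$ indices, and $\tau_i^-=T$ for $\lfloor w/3\rfloor$ others. For the rest, choose nearly equal values $\tau_i^+$ so that $\sum_i\tau_i^+=\sum_{h>0}m_h$. Then $\sum_i\tau_i^-=\sum_{h<0}m_h$, and all targets lie in $[T-22\epsilon\ell,T]\subset[T-L/10,T]$.

Assign the indices to the paths by a uniformly random bijection, and consider the upper halves. A \emph{type} is the set of paths with given values of $t^+$ and $\tau^+$. With high probability, the size of every type is within $w^{2/3}$ of its expectation. By (\ref{eq:gauss}), this has the following consequences for $-1\leq v\leq2$.
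\begin{itemize}
\item[(a)] The number of paths with excess greater than $vs$ is $(e^{-\pi(1+v)^2/4}+O(\epsilon))w$.
\item[(b)] If $vs$ is an integer, the number with excess exactly $vs$ is $(f(v)+O(\epsilon))w/\sigma$, where $f(v)=\sqrt{\pi/2}\,(1+v)e^{-\pi(1+v)^2/4}$.
\item[(c)] If some path has deficit $d\geq1$, then at least $w/D^2$ paths have deficit $d$. (Consider those with target $T$.)
\end{itemize}

\begin{lemma}\label{lem:plan}
Suppose that (a)--(c) hold. The upper halves can be cut into segments, and these arranged into sequences, so that each sequence begins with the initial segment of a path and meets the target of that path. Moreover, the gaps between consecutive segments can be divided into classes such that in each class
\begin{itemize}
\item[(i)] all gaps are followed by the same number of elements in their sequences;
\item[(ii)] for some $0\leq a\leq2\sigma$, every segment before a gap ends at height at most $a$, and every segment after a gap begins at height at least $a+3K$;
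\item[(iii)] there are at least $w/D^2$ gaps.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta=\lfloor s/2\rfloor$. We proceed in four steps.

\emph{Step 1.} For each $0<e<L$, split the paths of excess $e$ into two nearly equal groups. Those in the first group give their top $e$ elements to distinct receivers of deficit $\theta+e$, and those in the second to distinct receivers of deficit $\theta+L+e$. There are enough receivers by (b), since $f(0)/2<0.29$ and $f(-1/2)>0.51$. Call these receivers \emph{raised}. They now end below height $T+L$ and lack $\theta$ or $\theta+L$ elements. Each of these two values occurs $\Theta(\delta w)$ times.

\emph{Step 2.} For $L\leq e\leq\theta$, every donor of excess $e$ serves a receiver of deficit $e$. This is possible by (b), since $\epsilon$ is much smaller than $\delta$ and
$$\frac{f(-v)}{f(v)}=\frac{1-v}{1+v}e^{\pi v}\geq e^{0.9v}\qquad\text{for }0\leq v\leq1/2.$$

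\emph{Step 3.} By (a), up to errors $O(\delta w)$, there remain $e^{-9\pi/16}w\approx0.1708w$ donors, and $(1-e^{-\pi/16})w\approx0.1783w$ untouched receivers with deficit greater than $\theta$. Give each donor its own untouched receiver, its \emph{cap}, using those with the largest deficits. Then all caps have deficit greater than $\theta+2L$. Since $1-e^{-0.04\pi}<0.12$, every receiver with deficit greater than $0.6s$ is a cap.

The raised receivers and the non-caps with deficit greater than $\theta$ number less than $0.01w$. More than $0.02w$ donors have excess at least $1.2s$, as $e^{-1.21\pi}>0.022$. Let distinct such donors serve all these receivers. All donors still have excess greater than $\theta$.

\emph{Step 4.} Call the unfinished receivers that are not caps \emph{ordinary}. We maintain that their deficits are at most $\theta+L$. If the excess of some donor is at most the deficit of its cap, it serves the cap and becomes finished or ordinary. Otherwise, if a donor remains, there is an ordinary receiver, because the total excess is zero. Let any donor serve it.

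After serving an ordinary receiver, a donor has excess greater than $(\theta+2L)-(\theta+L)=L$. If a donor serves its cap at once, its new deficit is at most $T-\theta\leq\theta+L$. If it does so later, its new deficit is less than that of the last ordinary receiver it served. So the invariant is preserved. When no donors remain, no receivers remain either.

Finally, we define the classes. For each $d$, one class consists of the gaps that follow an initial segment and are followed by $d$ elements. Take $a=T-d$. A donor of excess at least $L$ supplies a piece beginning at height at least $T-d+0.9L\geq a+3K$. The pieces of Step 1 begin even higher. Property (iii) follows from (c). Here we note that the deficits created in Step 4, being at most $\theta+L$, also occur among the original paths, by (b). The second gaps of the raised receivers form two more classes, according to the number of elements that follow. For these take $a=T+L$; their pieces begin above height $T+s/2$.
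\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
For $0\leq h\leq t$, let $S(h,t)$ be the set of elements of $A_h$ whose path reaches height $t$. Given the matchings up to height $t$, the set $S(h,t+1)$ is a fair random subset of $S(h,t)$. By (\ref{eq:disc}), with high probability all these sets have discrepancy at most $D^{-8}$. Given its size, a type is a uniformly random subset of the paths with the same $t^+$. So, with high probability, every type meets every level of non-negative height in a set of discrepancy at most $3D^{-8}$. Fix an outcome for which this and (a)--(c) hold, together with their mirror images.

Take the plan of Lemma \ref{lem:plan}, and permute the roles of the paths uniformly at random within each type. For a class of gaps, let $X$ be the set of top elements of the segments before the gaps, and $Y$ the set of bottom elements of the segments after them. On each level, $X$ is a union of at most $D^2$ sets, each a uniformly random subset of the elements of one type. There are at most $D$ levels. By (\ref{eq:disc}), with high probability $\sum_h\disc(X\cap A_h)\leq D^3\cdot4D^{-8}$, and likewise for $Y$, for every class.

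In each class, replace the planned links between segments by the bijection from Lemma \ref{lem:hall}. The new sequences are chains. By (i) and induction from the top, the number of elements following each segment is unchanged, so all targets are met. Do the same with the lower halves, and join the two halves at $A_0$.
\end{proof}

\section{Grids of fixed dimension}\label{sect:fixed}

\begin{theorem}\label{thm:fixed}
For every $n\geq3$ there exists $\epsilon>0$ such that the conclusion of Theorem \ref{thm:main} holds for all sufficiently large $k$.
\end{theorem}

The previous argument breaks down here. In $[k]^3$, a path ending in the face $x_1=k-1$ can only be continued inside that face. The face has $O(k)$ elements on each level and there are $\Theta(k)$ different deficits, so we cannot match each deficit separately. Instead, we match paths by their approximate lengths and adjust the cuts afterwards. This finishes almost all chains. The remaining errors are moved away from the faces in two steps, and are then cancelled using two opposite corners of the grid. The last part follows the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}.

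Choose constants
$$1/n\gg\kappa\gg\gamma_1\gg\gamma_2\gg\delta\gg\rho_2\gg\rho_1\gg\rho_0\gg1/N\gg\epsilon,$$
each sufficiently small in terms of the previous ones, and let $k\to\infty$. The constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ depend only on $n$ and $\kappa$, unless a subscript indicates otherwise.

The ratio $m_h/k^{n-1}$ equals $F(h/k)+o(1)$, where $F$ is the density of a sum of $n$ independent uniform variables on $[-1/2,1/2]$. This function is Lipschitz, and strictly decreasing on $[0,n/2]$. We have $\ell/k\to1/F(0)$. The limit is $4/3$ for $n=3$ and $3/2$ for $n=4$, and it is always at most $\sqrt n$, since $F$ has variance $n/12$. Hence $1.1\ell<(n/2-\kappa)k$.

Let $u=\lfloor\epsilon k\rfloor$, and let $H$ be the multiple of $u$ nearest to $\kappa k$. A height $h$ is \emph{moderate} if $|h|\leq(n/2-\kappa)k$, in which case $m_h=\Theta(w)$. It is \emph{marked} if it is also divisible by $u$. An element is \emph{$\gamma$-low} if all its coordinates are at most $(1-\gamma)k$; \emph{$\gamma$-high} is the mirror notion.

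\subsection{Regular sets of paths}

Partition $\{0,\dots,k-1\}$ into $O_\epsilon(\log k)$ intervals, so that every interval $I$ with $|I|>1$ has distance at least $|I|/\epsilon$ from both $0$ and $k-1$. A \emph{cell} is a product of $n$ of these intervals. Let $U^+$ be the union of the cells meeting $U$, and $U^-$ the union of the cells contained in $U$.

\begin{lemma}\label{lem:cells}
If $U$ is an up-set and $a,b$ are moderate with $b-a\geq k/N^2$, then $d_a(U^+)\leq(1+\sqrt\epsilon)d_b(U^-)$.
\end{lemma}

\begin{proof}
Given $x$, round its first $i$ coordinates down, and the others up, to the ends of their intervals. Let $V_i$ be the set of those $x$ for which the result lies in $U$. These are up-sets, and $U^+=V_0\supset\dots\supset V_n=U^-$. On a line in direction $i$, the set $V_{i-1}\setminus V_i$ is either empty or a single interval $I$, followed by at least $|I|/\epsilon$ elements of $V_i$.

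Let $K=\lfloor k/(3nN^2)\rfloor$. If $I$ meets the heights $[h,h+K)$, then its line contains at least $\min\{|I|/\epsilon,K\}\geq|I|K/(\epsilon k)$ elements of $V_i$ with heights in $[h,h+3K]$. Summing over the lines and using that densities are monotone, we get
$$d_h(V_{i-1})\leq(1+O(\epsilon N^2))\,d_{h+3K}(V_i).$$
Apply this for $i=1,\dots,n$.
\end{proof}

Extend each path at both ends to a maximal chain, using independent runs of the flow. This defines $P(h)$ for every height $h$. The new elements serve only for comparisons and are not counted as part of $P$. A set $\mathcal X$ of paths is \emph{$\rho$-regular} if
$$|\{P\in\mathcal X:P(h)\in V\}|=\big((1\pm\rho)|\mathcal X|+o(w)\big)d_h(V)+o(k),$$
uniformly over all marked $h$ and all unions $V$ of cells. It is \emph{regular} if this holds with $\rho=0$. Let $\bar t^\pm$ be $t^\pm$ rounded down to a multiple of $u$. In this section, a \emph{type} is the set of paths with given $\bar t^+$ and $\bar t^-$. The number of types is bounded.

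\begin{lemma}\label{lem:regular}
With high probability every type is regular, and the joint distribution of $\bar t^+$ and $\bar t^-$ over the paths is within $o(1)$ of the product of its marginals. Also, a uniformly random subset of given size of a $\rho$-regular set is $\rho$-regular with high probability.
\end{lemma}

\begin{proof}
Suppose that for each cell $B$ and marked $h$ we have a random count with variance $O(wd_h(B)+k)$. There are $O_\epsilon(\log^nk)$ such counts. By Chebyshev's inequality, with high probability each differs from its mean by at most
$$k^{0.1}\sqrt{wd_h(B)+k}\leq k^{-0.1}wd_h(B)+2k^{0.6}.$$
Summed over any set of cells, these errors are within those allowed. This proves the last statement.

Now let $h\geq0$, and count paths with $P(h)\in B$. For $a\geq h$, the path through a given element of $A_h$ reaches height $a$ with probability $m_a/m_h$. For $a\leq h$, the paths with $t^+<a$ can be indexed by their top elements, and the expected number with $P(h)\in B$ is $(w-m_a)d_h(B)$. In both cases the count is a sum of indicators with non-positive covariances, since the matchings are independent and their images are fair. So the variance is at most the mean. Taking differences, we get that the paths with given $\bar t^+$ satisfy the required estimate at height $h$.

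Next, condition on the upper halves and their extensions. Each path has $t^-\geq b$ with probability $m_{-b}/w$, again with non-positive covariances. A second application of the first paragraph gives the estimate for types, and also their sizes. The case $h<0$ is symmetric.
\end{proof}

Fix such an outcome. We make only boundedly many further random choices of subsets, and assume that the conclusion of Lemma \ref{lem:regular} holds for all of them.

\begin{lemma}\label{lem:tight}
Let $a,b$ be marked, with $b-a\geq\zeta k$, where $1/(4N)\leq\zeta\leq1$. Let $\mathcal X,\mathcal Y$ be $\frac{\zeta}{100n}$-regular sets with $|\mathcal X|=|\mathcal Y|=\Omega_\epsilon(w)$. Then all but $o(k)$ of the paths $P\in\mathcal X$ can be matched to distinct $Q\in\mathcal Y$ with $P(a)\leq Q(b)$.
\end{lemma}

\begin{proof}
Let $a<a'<b'<b$ be equally spaced. Take $\mathcal X'\subset\mathcal X$ with $|\mathcal X'|\leq0.55|\mathcal X|$. Let $U$ be the up-set generated by the elements $P(a)$, $P\in\mathcal X'$, and put $\theta=\zeta/(50n)$. By regularity and Lemma \ref{lem:cells},
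$$|\mathcal X'|\leq(1+\theta)|\mathcal X|d_{a'}(U)+o(k),$$
and $\mathcal X'$ has at least $(1-\theta)|\mathcal Y|d_{b'}(U)-o(k)$ neighbours. If $d_{a'}(U)\geq2/3$, this exceeds $|\mathcal X'|$. Otherwise, Lemma \ref{lem:expand} gives $d_{b'}(U)\geq(1+\zeta/(7n))d_{a'}(U)$. In both cases there are at least $|\mathcal X'|-o(k)$ neighbours. The same holds for subsets of $\mathcal Y$ of size at most $0.55|\mathcal Y|$. Passing to complements gives this bound for all subsets of $\mathcal X$, and the defect form of Hall's theorem applies.
\end{proof}

A multiset of paths is \emph{$\xi$-sparse} if, for every union $V$ of cells, at most $\xi wd_{2H}(V)+o(k)$ of its members satisfy $P(2H)\in V$.

\begin{lemma}\label{lem:slack}
There is $C=O(1)$ with the following property. Let $\xi>0$ be a constant, let $\mathcal X$ be $\xi$-sparse, and let $\mathcal Y$ be regular with $|\mathcal Y|\geq C\xi w$. Then all members $P$ of $\mathcal X$ can be matched to distinct $Q\in\mathcal Y$ so that
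\begin{itemize}
\item[(i)] $P(2H)\leq Q(3H)$.
\end{itemize}
They can also be matched so that
\begin{itemize}
\item[(ii)] $Q(H)\leq P(2H)$ and $Q(H)$ is $\gamma_1$-low.
\end{itemize}
\end{lemma}

\begin{proof}
We check Hall's condition for a non-empty $\mathcal X'\subset\mathcal X$, starting with (ii). Let $W$ be the down-set generated by the elements $P(2H)$, $P\in\mathcal X'$, and let $\omega=d_{3H/2}(W)$. The mirror image of Lemma \ref{lem:cells} gives $|\mathcal X'|\leq2\xi w\omega+o(k)$. As $n\geq3$, every element of $A_{2H}$ has two coordinates that are at least $H$. So $w\omega=\Omega(k)$.

Let $W'$ be the down-set of $\gamma_1$-low elements of $W$. The map $x\mapsto\lfloor(1-\gamma_1)x\rfloor$ sends $W\cap A_{3H/2}$ into $W'$, and is at most $2^n$-to-one. Its values have at most $n+1$ different heights, all at least $5H/4$. Hence $d_{5H/4}(W')=\Omega(\omega)$, and so $d_H((W')^-)=\Omega(\omega)$. By regularity, $\mathcal X'$ has at least $\Omega(|\mathcal Y|\omega)-o(k)\geq|\mathcal X'|$ neighbours.

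For (i), let $U$ be the up-set generated by the same elements, and $\omega=d_{5H/2}(U)$. Every element of $A_{2H}$ has two coordinates that can be increased by $H$, so again $w\omega=\Omega(k)$. We have $|\mathcal X'|\leq2\xi w\omega+o(k)$, and there are at least $|\mathcal Y|\omega/2-o(k)$ neighbours.
\end{proof}

\subsection{Finishing almost all chains}

Assign the sizes $\ell_i$ to the paths arbitrarily, and write $\ell(P)$ for the size assigned to $P$. Let $h^*$ be the least marked height with $h^*\geq\ell$. We \emph{reserve} the following paths.
\begin{itemize}
\item $\mathcal R_0$ is a random set of $\rho_0w$ paths with $\bar t^+,\bar t^-\geq\ell+H$.
\item Let $\mathcal C_1^+$ be the set of paths with $\bar t^+<H$ and $\delta k\leq\bar t^++\bar t^--\ell\leq2\delta k$. Take a random sample of $\rho_1w$ of them. Let $\mathcal R_1^+$ consist of the sampled paths for which $P(H)$ is $\gamma_1$-low.
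\item Let $\mathcal C_2^+$ be the set of paths with $\bar t^+<H$ and $5\delta k\leq\ell-\bar t^+-\bar t^-\leq6\delta k$. Take a random sample of $\rho_2w$ of them. Let $\mathcal R_2^+$ consist of the sampled paths for which $P(h^*)$ is $\gamma_2$-low and $P(-h^*)$ is $\gamma_2$-high. By regularity, only an $O(\gamma_2)$ proportion of the sample is rejected.
\item $\mathcal C_1^-,\mathcal R_1^-,\mathcal C_2^-,\mathcal R_2^-$ are the mirror images of these.
\end{itemize}
These choices are possible by Lemma \ref{lem:regular} and the properties of $F$. The unreserved paths in the four sets $\mathcal C_i^\pm$ are \emph{special}, and the other unreserved paths are \emph{ordinary}. There are $O(\delta w)$ special paths. After removing the reserved paths, the ordinary types are still regular and the special types are $\sqrt{\rho_2}$-regular.

The sum $\Delta$ of $\ell(P)-|P|$ over the reserved paths is $\Theta(\rho_2\delta kw)$. Let $S$ be the multiple of $u$ nearest to $20\delta k$, and let $M=\lfloor\Delta/(2S)\rfloor=\Theta(\rho_2w)$. Choose $M$ random unreserved paths with $\bar t^+\geq(n-\gamma_2)k/2$, and remove the top $S$ elements of each. These are the \emph{top corner segments}; they lie above all $\gamma_2$-low elements. Remove $M$ \emph{bottom corner segments} in the mirror way. Split the types according to which segments were removed. This preserves regularity, and from now on $t^\pm$ and $\bar t^\pm$ refer to the shortened paths.

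Over the unreserved paths, the sum of $|P|-\ell(P)$ is now $O(k)$. Let $s^\pm$ be the averages of $t^\pm$ over these paths, rounded to integers, so $s^\pm=\ell/2+O(\rho_2k)$. Give every path the targets $\tau^+(P)=s^+$ and $\tau^-(P)=\ell(P)-1-s^+$. Then $\tau^\pm(P)=s^\pm+O(\epsilon k)$.

\begin{claim}\label{claim:bulk}
The upper halves of the unreserved paths can be rearranged into chains, each containing one element of $A_0$, so that each either meets its target or is an initial segment of its own path. The paths that miss their targets form an $O(N^{-1/2})$-sparse set. The same holds for the lower halves.
\end{claim}

\begin{proof}
Write $s=s^+$, and call $\bar t^+-s$ the \emph{nominal excess} of a path. We first make a plan, using only the types of the paths and their nominal excesses. A \emph{block} is a sequence of paths that starts with a donor, and in which the excess of each further path has the sign opposite to the sum of the previous ones. We call these partial sums the \emph{carries}.

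A block describes a sequence of transfers in which one path is unfinished at any time. If the carry is positive, this path serves the next one. If the carry is negative, the next path serves it and becomes the unfinished one. The transfers form a tree on the block. In the end, only one path, the \emph{root}, is unfinished. We build disjoint blocks of between $N$ and $N+3$ paths in two phases; the last block of a phase may be shorter.

\emph{Phase 1} uses up all special paths. Their excesses are within $2H$ of $-s$ or $s$. Start each block with an ordinary donor whose excess is within $H$ of $s/2$, and repeat the following moves.
\begin{itemize}
\item To use a special receiver, append it, followed by an ordinary donor of excess about $s$.
\item To use a special donor, append an ordinary receiver of deficit about $0.8s$, the special donor, and an ordinary receiver of deficit about $0.2s$.
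\end{itemize}
In each move, choose the last path so that the carry returns to within $H$ of $s/2$. Every subinterval of $[-0.9s,1.1s]$ of length $H$ contains the excesses of $\Omega(w)$ ordinary paths, and we need only $O(\delta w)$ of them. So the moves are always possible. All carries have absolute value at least $s/4$.

In \emph{Phase 2}, build blocks greedily from the remaining paths, keeping all excesses and all carries at least $k/N$ in absolute value. When we get stuck, the remaining excesses of one sign lie in two intervals of length $2k/N$. Since $F$ is Lipschitz, an interval of length $x\geq u$ contains the excesses of $O(xw/k)$ paths. So there are $O(w/N)$ remaining paths of that sign.

The sum of all nominal excesses is $O(\epsilon kw)$, and each of the $O(w/N)$ blocks has sum $O(k)$. Hence the absolute values of all remaining excesses sum to $O(kw/N)$. Only $O(w/\sqrt N)$ of them can exceed $k/\sqrt N$, and only $O(w/\sqrt N)$ can be smaller. Thus $O(w/\sqrt N)$ paths are not in blocks.

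The \emph{pattern} of a block is its sequence of types, together with its phase. There are boundedly many patterns. By discarding blocks with $w/N$ paths in total, we may assume that every remaining pattern occurs $\Omega_\epsilon(w)$ times. Now permute the paths uniformly at random within each type. The paths in a given position of a given pattern form a regular set if their type is ordinary, and a $\sqrt{\rho_2}$-regular set otherwise.

Consider a transfer in a pattern, in which the donor has current nominal excess $e$ and the receiver has nominal deficit $d$. Let $g=\min\{e,s/4\}$, and let $a,b$ be the marked heights nearest to $s-d+g/3$ and $s-d+2g/3$. Apply Lemma \ref{lem:tight} to the two positions involved, with $\zeta=1/30$ in Phase 1 and $\zeta=1/(4N)$ in Phase 2. Since the transfers form a tree, the resulting matchings regroup all but $o(k)$ of the paths into new blocks with the same patterns. In every transfer of a new block, the receiver $P$ and the donor $Q$ satisfy $P(a)\leq Q(b)$.

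Carry out the transfers of the new blocks with the actual lengths and targets. The actual excesses and carries differ from the nominal ones by $O(N\epsilon k)$, which is much less than $k/N$. So all signs are as planned, each receiver ends below height $a$, and each piece begins above height $b$. Every transfer therefore produces a chain that meets its target.

The unfinished paths are the roots, the paths outside the retained blocks, and $o(k)$ others. Apart from these $o(k)$, they form a $\sqrt{\rho_2}$-regular set of size $O(w/\sqrt N)$.
\end{proof}

\subsection{Absorbing the rest}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Apply Claim \ref{claim:bulk}. We describe the first three steps for the upper side; their mirror images are performed as well.

\emph{Step 1.} Cut each unfinished upper half at height $2H$, and cut each $Q\in\mathcal R_0$ at height $\tau^+(Q)$. The elements cut off are \emph{spare}. By Lemma \ref{lem:slack}(i), the unfinished paths $P$ can be matched to distinct $Q\in\mathcal R_0$ with $P(2H)\leq Q(3H)$. Each such $Q$ has at least $\tau^+(P)$ spare elements, all above $Q(3H)$. Use some of them to bring $P$ to its target. Now the chains of all unreserved paths, and of the paths in $\mathcal R_0$, have the correct sizes.

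\emph{Step 2.} Divide the remaining spare elements of each path $P$ into at most $n/\delta$ pieces of size at most $\delta k$. All of them lie above $P(2H)$. Listing each path once for each of its pieces gives an $O(\rho_0/\delta)$-sparse multiset. Apply Lemma \ref{lem:slack}(ii), with $\mathcal Y$ the sample from $\mathcal C_1^+$. It lets us attach the pieces to the tops of distinct paths of $\mathcal R_1^+$.

\emph{Step 3.} Every chain coming from $\mathcal R_1^+$, whether or not it received a piece, is too long by fewer than $4\delta k$ elements. Remove the surplus from its bottom end. The largest removed element $y$ is $\gamma_1$-low and has height at most $-2H$.

By adding at most $\gamma_1k-1$ to each coordinate, we find $\Omega(\gamma_1^{n-1}w)$ elements above $y$ on a single level of height at most $-3H/2$. By Lemma \ref{lem:cells} and regularity, a proportion $\Omega(\gamma_1^{n-1})$ of the sample from $\mathcal C_2^-$ satisfies $Q(-H)\geq y$. Only an $O(\gamma_2)$ proportion of this sample was rejected, and there are at most $\rho_1w$ removed pieces. So we can attach these pieces greedily to the bottoms of distinct paths of $\mathcal R_2^-$.

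\emph{Step 4.} Now the corner segments are the only unused elements, and the only chains of incorrect size come from $\mathcal R_2^+\cup\mathcal R_2^-$. Each of these is too short, by fewer than $7\delta k$ elements. Each has a $\gamma_2$-low top element or a $\gamma_2$-high bottom element, and those not used in Step 3 have both. There are at most $2\rho_1w<M$ used ones. Complete each of them from its own corner segment at the appropriate end. Every corner segment still has at least $7\delta k$ elements.

List the elements of the $2M$ corner segments one segment after another, alternating between top and bottom segments. Since $\sum\ell_i=k^n$, the length of this list is the total deficit of the remaining chains. Cut the list into consecutive parts whose sizes are these deficits. Each part meets at most one top segment and at most one bottom segment. Its union with the corresponding chain is therefore a chain, and it has the correct size.
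\end{proof}

\section{Proof of the main theorem}\label{sect:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:large} covers $n\geq n_0$, and Theorem \ref{thm:fixed} covers all but finitely many $k$ for each $3\leq n<n_0$. Take the least of the finitely many values of $\epsilon$, and let $N_0$ exceed the size of every grid not covered.
\end{proof}

Since $\ell=\Theta(k\sqrt n)$ tends to infinity with $k^n$, we may take all $\ell_i\in\{\lfloor\ell\rfloor,\lceil\ell\rceil\}$ when $N_0$ is large. This gives Theorem \ref{thm:uniform} for $n\geq3$. For $n\leq2$, use the lines parallel to the first axis.

\begin{proof}[Proof of Corollary \ref{cor:small}]
Order the given numbers arbitrarily. For each $0<j<w$, some partial sum is within $\epsilon\ell/2$ of $j\ell$. These partial sums divide the numbers into $w$ groups, each with sum within $\epsilon\ell$ of $\ell$. Apply Theorem \ref{thm:main} to these sums, and cut the resulting chains.
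\end{proof}

\section{Concluding remarks}\label{sect:remarks}

Consider the spanning subgraphs of the comparability graph of $[k]^n$ that have no independent set larger than $w$. By Tur\'an's theorem, each has at least as many edges as a disjoint union of $w$ nearly equal cliques. Theorem \ref{thm:uniform} shows that this bound is attained in every large grid. For $k=2$, the minimum was determined asymptotically in \cite{STW}.

Our proof leaves finitely many grids undecided, and we have not computed $N_0$. In particular, it does not settle Conjecture \ref{conj:F} for small $n$. It also uses that the sides of the grid are equal. When one side is much longer than the others, the level sizes can be almost constant over a long range, and short paths become rare. We expect that this is only a limitation of the method.

\begin{conjecture}
For all positive integers $k_1,\dots,k_n$, the grid $[k_1]\times\dots\times[k_n]$ has a uniform chain partition.
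\end{conjecture}

\end{document}
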